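\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\qed}{\hspace*{\fill}\rule{3mm}{3mm}\quad}
\newcommand{\Pf}{\noindent {\em Proof.} }
\newcommand{\Rk}{\noindent {\em Remark.} }
\newcommand{\sect}[1]{\section{#1} \setcounter{equation}{0}}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\divg}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{A Pointwise Ricci Lower Bound from Integral Ricci Curvature}
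\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We turn an integral lower bound for the Ricci curvature into a pointwise one by a
conformal change with factor close to one. This works for every $p>n/2$ on noncollapsed
manifolds of dimension three and four, and in all dimensions if the Ricci curvature is
also bounded in $L^p$.
\end{abstract}

\sect{Introduction}

Much of comparison geometry survives when a lower bound on the Ricci curvature holds only
in an integral sense. This is known for the heat kernel upper bound \cite{g}, volume
comparison \cite{pw1}, the Cheeger--Yau heat kernel lower bound \cite{cy,dw}, Myers'
theorem \cite{a} and the Cheeger--Colding theory \cite{pw2,tz,dwz}. In each case the
classical proof is run again while an error term is kept under control. In this paper we
remove the error from the metric itself.

Throughout, $(M,g)$ is a closed connected Riemannian manifold of dimension $n\geq3$. For
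$\lambda\in\R$ let $\rho_\lambda(x)$ be the least nonnegative number such that
$\Ric\geq(n-1)\lambda-\rho_\lambda(x)$ at $x$, and put
\[
\|f\|_p=\Big(\frac1{\vol M}\int_M|f|^p\Big)^{1/p},\qquad \bar k(p,\lambda)=\|\rho_\lambda\|_p .
\]
We prove the following.

\begin{theo}\label{main}
Let $p>n/2$, $\lambda\in\R$ and $D,v,\Lambda>0$. There are $\epsilon_0>0$ and $C$,
depending only on these numbers and $n$, with the following property. Suppose that
$\diam M\leq D$, $\vol M\geq v$ and $\bar k(p,\lambda)\leq\epsilon_0$. If $n\geq5$,
suppose also that $\|\Ric\|_p\leq\Lambda$. Then there is a smooth metric
$\tilde g=e^{-2u}g$ with
\[
0\leq u\leq C\bar k(p,\lambda),\qquad
\Ric_{\tilde g}\geq\big((n-1)\lambda-C\bar k(p,\lambda)\big)\,\tilde g .
\]
\end{theo}

Thus the Cheeger--Yau inequality, and every other classical comparison theorem, holds for
$\tilde g$ with only a shift in $\lambda$. If $\bar k(p,\lambda)\to0$ along a sequence of
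such manifolds, any Gromov--Hausdorff limit is a noncollapsed Ricci limit space. For
$\lambda=1$ the diameter bound is automatic \cite{a}, and we get an existence result.

\begin{coro}
Given $p>n/2$ and $v,\Lambda>0$ there is $\epsilon_0>0$ such that, if $\vol M\geq v$,
$\bar k(p,1)\leq\epsilon_0$, and $\|\Ric\|_p\leq\Lambda$ in case $n\geq5$, then $g$ is
conformal to a metric of positive Ricci curvature.
\end{coro}

Smallness is not needed if all small balls are noncollapsed, which is the setting of
\cite{tz}. Consider the conditions
\be\label{H}
\begin{gathered}
\diam M\leq D,\qquad \vol B(x,r)\geq\kappa r^n\quad(x\in M,\ r\leq1),\\
\int_M\rho_0^p\leq\Lambda\ \mbox{ if }n\leq4,\qquad \int_M|\Ric|^p\leq\Lambda\ \mbox{ if }n\geq5 .
\end{gathered}
\ee

\begin{theo}\label{large}
Given $p>n/2$ and $D,\kappa,\Lambda,\delta>0$ there is $K$ such that every metric
satisfying (\ref{H}) has a conformal metric $\tilde g=e^{-2u}g$ with $0\leq u\leq\delta$
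and $\Ric_{\tilde g}\geq-K\tilde g$.
\end{theo}

Whether the volume hypothesis is needed depends on the dimension.

\begin{theo}\label{coll}
{\rm(a)} If $n=3$ and $p\geq2$, Theorem \ref{main} holds without the hypothesis
$\vol M\geq v$.

{\rm(b)} Let $n\geq6$ and $n/2<p<\infty$, or $n=5$ and $5/2<p<4$. There are $\lambda<0$
and closed manifolds $(M_i^n,g_i)$, with $\diam M_i$ and $\|\Ric\|_p$ bounded and
$\bar k(p,\lambda)\to0$, for which there are no uniformly bounded functions $u_i$ such
that the metrics $e^{-2u_i}g_i$ have a uniform lower Ricci bound.
\end{theo}

We do not know whether the volume hypothesis can be dropped when $n=4$, or whether the
bound on $\|\Ric\|_p$ can be dropped when $n\geq5$.

The closest earlier result is due to Carron, Mondello and Tewodrose \cite{cmt}. Under a
Kato condition they find a conformal metric and a {\em weighted} measure satisfying a
Bakry--\'Emery inequality of dimension $N>n$; for surfaces they get a true curvature
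bound. Their construction needs only the Laplacian of the conformal factor, whereas the
Ricci tensor sees its whole Hessian. In dimension four, Chang, Gursky and Yang \cite{cgy}
and Gursky and Viaclovsky \cite{gv} obtain conformal metrics of positive Ricci curvature
from positivity of the Yamabe constant and of $\int\sigma_2$. That is a two-sided
pinching condition, which no lower Ricci bound implies.

Our problem amounts to an Aleksandrov--Bakelman--Pucci estimate for a nondivergence
operator, without the sectional curvature hypothesis of \cite{ca}. As in \cite{cy,dw}, we
transplant functions from a model space. The resulting error term contains the Hessian of
the transplanting map, which a lower Ricci bound controls only in $L^2$, and this is too
weak for a direct estimate. We use 1) the recent solution of Pucci's conjecture in $\R^n$
\cite{ctw,hw}; 2) for $n\leq4$, a quadratic identity which remains effective at $n=4$,
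where the Cordes condition \cite{co} fails; 3) for $n\geq5$, a barrier along the singular
set; 4) an induction on the volume density.

\sect{Basic Facts on the Pucci Operator and Limit Spaces}

This section gathers the outside results that we need, together with two kinds of
comparison functions. We write $\Delta=\tr\nabla^2$, and $B_r$ denotes a ball about the
origin of $\R^n$. Norms written $L^s(U)$ are not normalized.

For a symmetric 2-tensor $H$ put
\[
Q(H)=\tr H+(n-2)\lambda_{\min}(H)=\min_{N\geq0,\ \tr N=1}\la g+(n-2)N,H\ra ,
\]
and write $Qu=Q(\nabla^2u)$. The function $Q$ is positively homogeneous and superadditive,
and $Q(H)\leq\frac{2n-2}n\tr H$. Its relevance comes from the formula, for
$\tilde g=e^{-2u}g$,
\be\label{conf}
\Ric_{\tilde g}=\Ric_g+\Delta u\,g+(n-2)\big(\nabla^2u+du\otimes du-|\nabla u|^2g\big).
\ee

Pucci's conjecture was proved by Chen, Trudinger and Wang \cite{ctw} and by Hung and Wu
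\cite{hw}.

\begin{theo}\label{pucci}
Let $a(x)$ be a measurable symmetric matrix on $B_5$ with $\tr a=1$ and $a\geq\alpha I>0$.
Let $s>\max\{n/2,\ n(1-(n-1)\alpha)\}$. If $w\in C^2(B_5)\cap C(\bar B_5)$ vanishes on
$\partial B_5$, then $\sup|w|\leq C(n,\alpha,s)\|a^{ij}w_{ij}\|_{L^s(B_5)}$.
\end{theo}

For the coefficients occurring in $Q$ we have $\alpha=1/(2n-2)$, and the threshold is
exactly $n/2$. We need a version in which the Hessian is bounded. The envelope argument
below is in the spirit of \cite{all}.

\begin{lem}\label{test}
Let $s>n/2$. For every compact $E\subset\bar B_3$ of positive measure there is
$\phi\in C_c^\infty(B_5)$ with
\[
\|\phi\|_{C^2}\leq C,\qquad Q\phi\geq 1_E-C|E|^{1/s},
\]
where $C=C(n,s)$. If $E$ is invariant under a compact group of orthogonal maps, $\phi$ may
be chosen invariant.
\end{lem}

\Pf Let $Q_\tau(H)=\tr H+(n-2+\tau)\lambda_{\min}(H)$, with $\tau>0$ so small that Theorem
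\ref{pucci} applies to the coefficients of $Q_\tau$. On the convex cone $\{Q_\tau\geq0\}$
we have
\be\label{cone}
Q(H)\geq c\tr H\geq c'|H|.
\ee
Choose a smooth $f\geq0$ with $f\geq1$ near $E$ and $\int f^s\leq2|E|$. Solve
$Q_\tau w=f$ in $B_5$ with zero boundary values \cite{cc}. Then $-b\leq w\leq0$, where
$b=C|E|^{1/s}$. We may assume that $b$ is small, since otherwise $\phi=0$ will do.

Put $w_0=b(|x|^2-17)$, and let $w_1=\max(w,w_0)$, extended by $w_0$. Then $w_1=w$ on $B_4$
and $w_1=w_0$ for $|x|^2\geq17$. Let $w_2$ be the least majorant of $w_1$ such that
$w_2-|x|^2/2$ is concave:
\[
w_2(x)=\sup\Big\{\sum t_j\big(w_1(x+y_j)-\tfrac12|y_j|^2\big):\ t_j\geq0,\ \sum t_j=1,\ \sum t_jy_j=0\Big\}.
\]
As $b$ is small, $w_0$ plus $17b$ times a fixed cutoff function is such a majorant. Hence
$w_2=w_0$ outside $B_{9/2}$. The condition $Q_\tau\geq0$ is preserved by translations,
convex combinations and suprema, so $w_2$ satisfies it. Being subharmonic and semiconcave,
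$w_2$ has bounded Hessian.

Where $w_2>w_1$, the function $w_2-|x|^2/2$ is affine on a segment through the point, so
$D^2w_2$ has an eigenvalue $1$. Almost everywhere else near $E$ we have $D^2w_2=D^2w$. By
(\ref{cone}), $Qw_2\geq c$ a.e.\ near $E$, and $Qw_2\geq0$ a.e. We take for $\phi$ a
mollification of $(w_2-w_0)/c$, averaged over the group if there is one. \qed

\medskip
Fix $p>n/2$ and $\kappa>0$. Let $\M(\epsilon)$ be the class of closed $n$-manifolds with
$\vol B(x,r)\geq\kappa r^n$ for all $x$ and all $r\leq1/\epsilon$, and with
\[
\int_M\rho_0^p\leq\epsilon\ \mbox{ if }n\leq4,\qquad\int_M|\Ric|^p\leq\epsilon\ \mbox{ if }n\geq5 .
\]
This class is preserved by enlarging the metric by a constant factor. A metric satisfying
(\ref{H}) enters any given $\M(\epsilon)$ after enlargement by a definite factor. A
{\em blow-up sequence} is a pointed Gromov--Hausdorff convergent sequence
$(M_i,x_i)\to(X,x)$ with $M_i\in\M(\epsilon_i)$ and $\epsilon_i\to0$.

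For $n\geq5$ we also fix $p_*>n$ with $W^{1,p}\subset L^{p_*}$ locally in $\R^n$, and a
small $\delta_0>0$, to be chosen in Lemma \ref{chart}. Let $r_*(y)$ be the supremum of the
radii $r$ for which $B(y,r)$ carries coordinates with $|g_{ij}-\delta_{ij}|\leq\delta_0$
and $r^{1-n/p_*}\|\partial g_{ij}\|_{L^{p_*}}\leq\delta_0$. This function is 1-Lipschitz.

The following facts are from \cite{pw1,pw2,tz,dwz}, where the theory of \cite{chc} is
extended to integral bounds.

\begin{theo}\label{facts}
{\rm(a)} For small $\epsilon$, the following hold uniformly on balls of bounded radius $r$
in $M\in\M(\epsilon)$: the bound $\vol B\leq Cr^n$; the $L^1$ Sobolev inequality; the
$L^2$ Poincar\'e inequality; the maximum principle and interior gradient estimate for
$\Delta f=$ constant; and the existence of cutoff functions with
$|\nabla\zeta|^2+|\Delta\zeta|\leq Cr^{-2}$.

{\rm(b)} If $d$ is the distance from a point, then $\Delta d\leq(n-1)/d+\psi$ with
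$\int\psi^{2p}\leq C\epsilon$. For $r\leq R$,
\[
\big(r^{-n}\vol B(y,r)\big)^{1/2p}\geq\big(R^{-n}\vol B(y,R)\big)^{1/2p}-C(R^{2p-n}\epsilon)^{1/2p}.
\]

{\rm(c)} Along a blow-up sequence the volumes of balls converge. In $X$ the ratio
$r^{-n}\vol B(y,r)$ is nonincreasing; its limit at $r=0$ is the {\em density} at $y$. If
the ratio is constant, $X$ is a metric cone with vertex $y$. Such a cone splits as
$\R^k\times C(Y)$, where $\Sigma=\R^k\times\{\mbox{tip}\}$ is the set of all its vertices.

{\rm(d)} Let $n\geq5$. The set $\mathcal R\subset X$ of points of Euclidean density is
open and connected, and its complement has dimension at most $n-2$. If $y_i\to y$, then
$\liminf r_*(y_i)>0$ when $y\in\mathcal R$, and $r_*(y_i)\to0$ otherwise.
\end{theo}

The next lemma is a standard consequence. Here $\Ric_+$ is the positive part of the Ricci
tensor.

\begin{lem}\label{coord}
Let $(M_i,o_i)\to(\R^k\times C(Y),o)$ be a blow-up sequence, with $o=(0,\mbox{tip})$. On
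$B(o_i,10)$ there are uniformly Lipschitz functions $u^1,\dots,u^k,h$ with $\Delta u^a=0$
and $\Delta h=n$, which converge uniformly to the coordinates of $\R^k$ and to
$d(o,\cdot)^2/2$. Let $(f,H)$ be any of the pairs $(u^a,\nabla^2u^a)$, $(h,\nabla^2h-g)$,
and let $G$ be any of the functions
\[
\la\nabla u^a,\nabla u^b\ra-\delta_{ab},\qquad\la\nabla u^a,\nabla h\ra-u^a,\qquad|\nabla h|^2-2h .
\]
Then $\int_{B(o_i,10)}\big(|H|^2+\Ric_+(\nabla f,\nabla f)+G^2+|\nabla G|^2\big)\to0$.
\end{lem}

\Pf Let $b=d(o_i,\cdot)^2/2$. By Theorem \ref{facts}(b), the positive part of the measure
$\Delta b-n$ tends to zero on bounded sets. Its integral against any compactly supported
radial function tends to zero too, since the limiting volume ratio is constant. So its
total variation tends to zero on bounded sets.

Solve $\Delta h=n$ on a large smooth domain, with boundary values $b$. Then $h$ is
bounded, so $\nabla(h-b)\to0$ in $L^2$. By the gradient estimate, $h-b\to0$ uniformly in
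the interior, and $|\nabla h|^2-2h\to0$ in $L^2$. Integrating Bochner's formula
\[
\tfrac12\Delta(|\nabla h|^2-2h)=|\nabla^2h-g|^2+\Ric(\nabla h,\nabla h)
\]
against a cutoff function proves the assertions about $h$.

Construct $h^a$ in the same way at the vertex $(e_a,\mbox{tip})$, and put
$u^a=h-h^a+\frac12$. If $h',h''$ belong to vertices $o',o''$, the gradient of
$\la\nabla h',\nabla h''\ra-h'-h''$ tends to zero in $L^2$. So this function tends to a
constant. Averaging over a small ball about $o'$ shows that the constant is
$-d(o',o'')^2/2$. The remaining assertions follow. \qed

\medskip
Finally we recall Simon's absorption lemma \cite{s}. Let $\Phi$ be a monotone, subadditive,
finite set function on $B(x,2R)$. Suppose that
\be\label{abs}
\Phi(B(y,r))\leq\delta\,\Phi(B(y,8r))+Kr^{-\beta}\qquad\mbox{whenever }B(y,16r)\subset B(x,2R),
\ee
where $\delta$ is small in terms of $\beta$ and the volume doubling constant. Then
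$\Phi(B(x,R))\leq CKR^{-\beta}$. Indeed, let $\Gamma$ be the supremum of
$r^\beta\Phi(B(y,r))$ over $B(y,2r)\subset B(x,2R)$. Covering $B(y,r)$ by balls of radius
$r/16$ gives $\Gamma\leq C\delta\Gamma+CK$.

\sect{Estimate of the Drift Term}

Following Fabes and Stroock \cite{fs}, we study the adjoint equation. An {\em adjoint
solution} on $M$ is a smooth tensor $A=mg+(n-2)N$, with $N\geq0$ and $\tr N=m>0$, such that
\be\label{adj}
\int_M\la A,\nabla^2\phi\ra=0\qquad\mbox{for all }\phi\in C^2(M).
\ee
Note that $\la A,H\ra\geq m\,Q(H)$. From now on each member $M_i$ of a blow-up sequence
carries an adjoint solution $A_i$.

Suppose that the limit is a cone $X=\R^k\times C(Y)$, and keep the notation of Lemma
\ref{coord}. Write points of $\R^n$ as $(y,z)\in\R^k\times\R^{n-k}$. We call a function or
a set {\em invariant} if it depends only on $(y,|z|)$. Such functions can be composed with
\[
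\pi_i=\Big(u^1,\dots,u^k,\ \big(2h-\textstyle\sum(u^a)^2\big)_+^{1/2}\Big)
\]
and with the limit map $\pi$ on $X$. When $k=n$ we omit the last component.

We say that {\em the drift vanishes} on an open set $\Omega\subset B(o,6)$ if the following
holds for every compact subset of $\Omega$, with $K_i$ its counterpart in $M_i$. The
integrals $\int_{K_i}m_i$ are bounded, and
\[
\int_{K_i}m_i|G|\to0,\qquad\int\zeta_i\la A_i,H\ra\to0
\]
for all $G,H$ as in Lemma \ref{coord} and all $\zeta_i$ supported in $K_i$ with bounded
$C^1$ norms.

\begin{lem}\label{trans}
Suppose the drift vanishes on $\Omega$. If $\phi\in C_c^\infty(\R^n)$ is invariant and
$\pi^{-1}({\rm supp}\,\phi)\subset\Omega$, then
\[
\limsup\int m_i\,(Q\phi)\circ\pi_i\leq0 .
\]
If $k=n$ and $\Omega=B(o,6)$, the same holds for any sequence
$\phi_i\in C_c^\infty(B_5)$ with bounded $C^2$ norms.
\end{lem}

\Pf Write $\phi=\hat\phi(y,(|y|^2+|z|^2)/2)$, with $\hat\phi$ smooth and supported near
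the image of ${\rm supp}\,\phi$. For $f=(u^1,\dots,u^k,h)$ we have
\[
\nabla^2(\hat\phi\circ f)=\hat\phi_h\,g+\hat\phi_{\alpha\beta}\,df^\alpha\otimes df^\beta+\hat\phi_\alpha H^\alpha .
\]
The same formula holds in $\R^n$, where $H$ and $G$ vanish. The eigenvalues of the second
term depend continuously on $(\hat\phi_{\alpha\beta})$ and the Gram matrix of the
$df^\alpha$. So, for any $\delta>0$ and large $i$, the value of $Q$ on the first two terms
is at least $(Q\phi)\circ\pi_i-\delta-C_\delta\sum|G|$. Now apply (\ref{adj}) to
$\hat\phi\circ f$. If $k=n$, use $\phi_i(u^1,\dots,u^n)$; then all the constants depend
only on $\|\phi_i\|_{C^2}$. \qed

\medskip
The aim of this section is the following.

\begin{prop}\label{drift}
If the integrals $\int_{B(o_i,50)}m_i$ are bounded, the drift vanishes on $B(o,6)$.
\end{prop}

\noindent{\em Proof for $n\leq4$.} We drop the index $i$. The idea is that $A$ is, up to an
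error in $L^2$, the first Newton tensor of a Hessian. Put $T(S)=(\tr S)g-S$ and
$P=mg-(n-2)N$. Then $A=T(P)$, $\tr P=2m$, $P\geq-(n-3)mg$, and
\[
\la T(P),P\ra=4m^2-|P|^2\geq(n-1)(4-n)m^2\geq0 .
\]

Solve $\Delta w=2m$ with zero boundary values on a smooth domain between $B(o,14)$ and
$B(o,15)$. Testing with truncations of $w$ and using the Sobolev inequality gives
$\|\nabla w\|_{L^1}\leq C$. Let $S=\nabla^2w$ and $Z=P-S$. Then
\[
\tr Z=0,\qquad A=T(S)-Z,\qquad\divg T(S)=-\Ric(\nabla w).
\]
Expanding $\la T(Z),Z\ra=-|Z|^2$ and using $\la T(P),P\ra\geq0$, we obtain
\be\label{key}
|Z|^2+\Ric(\nabla w,\nabla w)\leq2\la A,S\ra-\divg\big(T(S)\nabla w\big).
\ee

Since $p>n/2$, we can choose $1\leq a<\frac n{n-2}$ such that $s=\frac{(a+1)n}{n-1}$
exceeds $\frac{2p}{p-1}$. We also have $2a<s$. Fix $t$ with
$\max\{2a,\frac{2p}{p-1}\}\leq t<s$, and set
\[
\Phi(U)=\int_U\big(|Z|^2+\Ric_+(\nabla w,\nabla w)\big)+\|\nabla w\|^2_{L^s(U)} .
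\]
We claim that $\Phi(B(o,7))\leq C$. Let $B(y,16r)\subset B(o,14)$, and abbreviate
$\Phi_0=\Phi(B(y,8r))$ and $I=\|\nabla w\|_{L^t(B(y,8r))}$. The symbol $\lesssim$ allows a
factor $Cr^{-C}$. Note that $I\lesssim\Phi_0^{1/2}$.

For $b=1$ or $b=a$ we have
\[
\divg(|\nabla w|^b\nabla w)\geq|\nabla w|^b\big((2-b(n-3))m-b|Z|\big),
\]
and $2-b(n-3)>0$. Integrating against a cutoff function,
\be\label{mw}
\int_{B(y,2r)}(m+|Z|)|\nabla w|^b\lesssim I^b\,\Phi_0^{1/2}.
\ee
As $|S|\leq2m+|Z|$, the $L^1$ Sobolev inequality for $|\nabla w|^{a+1}$ gives
\be\label{sob}
\|\nabla w\|^{a+1}_{L^s(B(y,r))}\lesssim I^a\,\Phi_0^{1/2}.
\ee

Next let $\zeta$ be a cutoff function as in Theorem \ref{facts}(a), equal to $1$ on
$B(y,r)$ and supported in $B(y,2r)$. Subtracting a constant from $w$, we may assume that
$\|w\|_{L^{2n/(n-2)}(B(y,2r))}\lesssim I$. By H\"older's inequality,
\be\label{rho}
\int_{B(y,2r)}\rho_0\,(w^2+|\nabla w|^2)\lesssim I^2 .
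\ee
Bochner's formula for $\zeta$ reads, after multiplication by $w^2$,
\[
\int w^2\big(|\nabla^2\zeta|^2+\Ric(\nabla\zeta,\nabla\zeta)\big)
=\int w^2(\Delta\zeta)^2+2w\,T(\nabla^2\zeta)(\nabla\zeta,\nabla w),
\]
and therefore
\be\label{cut}
\int w^2\big(|\nabla^2\zeta|^2+\Ric_+(\nabla\zeta,\nabla\zeta)\big)\lesssim I^2 .
\ee
Apply (\ref{adj}) to $\zeta w$, and integrate $w\la T(S),\nabla^2\zeta\ra$ by parts. This
gives
\[
\int\zeta\la A,S\ra=\int(T(S)-2A)(\nabla w,\nabla\zeta)-w\Ric(\nabla w,\nabla\zeta)+w\la Z,\nabla^2\zeta\ra .
\]
Now integrate (\ref{key}) against $\zeta$. By (\ref{mw}), (\ref{rho}), (\ref{cut}) and the
Cauchy--Schwarz inequality,
\be\label{en}
\int_{B(y,r)}\big(|Z|^2+\Ric_+(\nabla w,\nabla w)\big)\lesssim I\,\Phi_0^{1/2}.
\ee

Interpolation between $L^1$ and $L^s$ gives $I\leq C\Phi_0^{(1-\theta)/2}$ for some
$\theta>0$. So (\ref{sob}) and (\ref{en}) bound $\Phi(B(y,r))$ by powers of $\Phi_0$ with
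exponents less than one. Young's inequality yields (\ref{abs}) for every $\delta>0$, with
$\beta$ independent of $\delta$. The claim follows.

Let $f,H,G$ be as in Lemma \ref{coord}. Since $\tr H=0$ and $\divg H=\Ric(\nabla f)$, for
$\zeta$ supported in $B(o,7)$ we have
\[
\int\zeta\la A,H\ra=\int H(\nabla\zeta,\nabla w)+\zeta\Ric(\nabla f,\nabla w)-\zeta\la Z,H\ra,
\]
\[
\int\zeta\,m\,G^2=-\frac12\int\la\nabla w,\nabla(\zeta G^2)\ra .
\]
Both tend to zero when $\|\zeta\|_{C^1}$ is bounded, by the claim and Lemma \ref{coord}.
\qed

\medskip
For $n\geq5$, and again in the next section, we use an induction on the density. Arguments
of this type go back to Federer's dimension reduction; compare \cite{cn}.

Suppose that to each $(M,A)$, with $M\in\M(\epsilon)$ and $\epsilon$ small, we assign a
finite measure $\E$ and positive numbers $W(B)$, where $B$ runs over the balls of radius
at most $1$. We assume that rescaling $g$ or $m$ multiplies $\E$ and $W$ by a common
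factor, and that $\E(B)/W(B)$ is bounded for each fixed $(M,A)$. A point $y$ in the limit
of a blow-up sequence is {\em bad} if, along a subsequence, there are balls $B(y_i,r_i)$
with $y_i\to y$, $r_i\to0$ and $\E/W\to\infty$.

\begin{lem}\label{blow}
Suppose that every blow-up sequence $(M_i,x_i)\to(X,x)$, normalized by $W(B(x_i,1))=1$,
has the following two properties.

{\rm(i)} For fixed $\sigma\leq1/2$ and $y_i\in B(x_i,2)$, the numbers $W(B(y_i,\sigma))$
are bounded.

{\rm(ii)} Assume that $X$ is a cone, that all bad points are vertices, and that some bad
point $o$ lies in $\bar B(x,1)$. Then, along a subsequence, $B(x_i,1)$ is covered by a set
of bounded $\E$-measure and by balls $B^j$, with centers in $B(x_i,2)$ and radii at most
$1/2$, such that $\sum_jW(B^j)\leq1/2$.

Then there are $\epsilon$ and $C$ such that $\E(B)\leq C\,W(B)$ for all
$M\in\M(\epsilon)$, all $A$, and all balls of radius at most $1$.
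\end{lem}

\Pf By (i), $\E$ stays bounded near each point of $B(x,2)$ which is not bad. So if the
conclusion fails, rescaling the offending balls to radius one produces a bad point.

Let $\theta_*$ be the supremum of the densities of all bad points of all blow-up
sequences. By a diagonal argument, the vertex of a tangent cone at a bad point is bad for
another sequence, and so is the vertex of a limit of cones with bad vertices. Hence there
is a sequence $(M_i,x_i)$ converging to a cone whose vertex is bad and has density
$\theta_*$. All volume ratios in this cone are at least $\theta_*$.

Let $\Gamma_i$ be the supremum of $\E/W$ over the balls $B(y,r)\subset M_i$ with
$d(y,x_i)+4r\leq1$. It is finite and, along a subsequence, tends to infinity. Choose such
a ball with $\E/W\geq\frac34\Gamma_i$, rescale it to radius one, and normalize. This gives
a new blow-up sequence, with limit $(X,x)$.

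By Theorem \ref{facts}(b), all volume ratios in $X$ are at least $\theta_*$. A bad point
of $X$ has density at most $\theta_*$, so its volume ratio is constant and it is a vertex
of $X$. There is a bad point in $\bar B(x,1)$, because the $\E$-measure of the unit ball
tends to infinity. The balls $B^j$ in (ii) are among those used to define $\Gamma_i$.
Therefore $\frac34\Gamma_i\leq C+\frac12\Gamma_i$, a contradiction. \qed

\medskip
In a coordinate chart the arguments of \cite{fs} apply.

\begin{lem}\label{chart}
Let $n\geq5$. If $\delta_0$ is small enough, then for $r\leq r_*(y)/100$,
\[
\|m\|_{L^{n/(n-1)}(B(y,r))}\leq\frac Cr\int_{B(y,2r)}m,\qquad\int_{B(y,2r)}m\leq C\int_{B(y,r)}m .
\]
\end{lem}

\Pf Rescale a coordinate ball in the chart to $B_1$. There (\ref{adj}) says that
$\int a^{ij}(\phi_{ij}-\Gamma^l_{ij}\phi_l)\,m=0$, where $a=A/m$ is uniformly elliptic and
the Christoffel symbols have $L^n$ norm at most $C\delta_0$.

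Given a smooth $f>0$, let $w$ be convex with $\det D^2w=f^n$ in $B_1$ and zero boundary
values. Then $a^{ij}w_{ij}\geq cf$, and $|w|+|Dw|\leq C\|f\|_{L^n}$ on $B_{3/4}$ by
Aleksandrov's estimate. Testing with $w$ times a cutoff function gives
\[
\|m\|_{L^{n/(n-1)}(B_{1/2})}\leq C\|m\|_{L^1(B_1)}+C\delta_0\|m\|_{L^{n/(n-1)}(B_1)} .
\]
The absorption lemma yields the first inequality.

For the second, take $\phi=(1-|x|^2)_+^l$, with $l=l(n)$ so large that
$a^{ij}\phi_{ij}\geq(1-|x|^2)^{l-2}$ for $1/4\leq|x|\leq1$. The first inequality, applied
on Whitney balls of $B_1$, bounds the term containing the Christoffel symbols by
$C\delta_0\int_{B_1}(1-|x|^2)^{l-2}m$. This can be absorbed, and we get
$\int_{B_{1/2}}m\leq C\int_{B_{1/4}}m$. Iterating gives the result for geodesic balls. \qed

\medskip
\noindent{\em Proof of Proposition \ref{drift} for $n\geq5$.} Fix $b$ and $\gamma$ with
\[
\frac{n-2}{n-1}<b<1,\qquad1<\gamma<2-b .
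\]

{\em Step 1. The drift vanishes on $\Omega$ if $\int m_i(1+r_*^{-\gamma})$ is bounded on
compact subsets of $\Omega$.} Cover such a subset by balls $B$ whose radius $r$ is a small
multiple of $\min(1,r_*)$ and whose doubles have bounded overlap. The functions $u^a,h$
are uniformly Lipschitz, so the $W^{2,p_*}$ estimate in the chart gives
$\|H\|_{L^{p_*}(B)}\leq Cr^{n/p_*-1}$. By Lemma \ref{chart},
\[
\int_Bm_i(|H|+|G|)\leq\frac Cr\int_{2B}m_i .
\]
Thus the region $r_*\leq\tau$ contributes at most $C\tau^{\gamma-1}$ to
$\int m_i(|H|+|G|)$. On the region $r_*\geq\tau$, the functions $m_i$ are bounded in
$L^{n/(n-1)}$. There $H$ and $G$ are bounded in $L^{p_*}$ and tend to zero in $L^2$, hence
in $L^n$. This proves Step 1.

\medskip
By Theorem \ref{facts}(d) and compactness, there is $c_0\in(0,1)$ such that, for small
$\epsilon$, each ball of radius $r\leq1$ contains a point with $r_*\geq2c_0r$. Put
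\[
d\E=m\,r_*^{-\gamma}\,d\vol,\qquad W(B(y,r))=r^{-\gamma}\int_{B(y,2r)\cap\{r_*\geq c_0r\}}m .
\]
By Step 1, it suffices to prove that $\E(B)\leq C\,W(B)$. We verify the hypotheses of
Lemma \ref{blow}.

{\em Step 2. Property {\rm(i)}.} The normalization bounds $\int m_i$ on a ball of definite
size on which $r_*\geq c_0$. Since $\mathcal R$ is connected, the second inequality of
Lemma \ref{chart} bounds $\int m_i$ on every compact subset of $\mathcal R$. This gives
(i), and in fact for $y_i$ at any bounded distance from $x_i$. Hence $\E$ is bounded near
every point of $X$ which is not bad.

{\em Step 3. Property {\rm(ii)}.} Points of $\mathcal R$ are not bad, since $\E\leq W$ on
small balls near them. So $\Sigma$ is disjoint from $\mathcal R$, and $k\leq n-2$. By
Steps 1 and 2, the drift vanishes on $B(o,6)\setminus\Sigma$. Let $\mu$ be a weak limit of
$m_i\,d\vol$ on this set, pushed forward by $\pi$. By Lemma \ref{trans},
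$\int Q\phi\,d\mu\leq0$ for invariant $\phi\in C^\infty_c(B_6\cap\{z\neq0\})$.

Let $\psi=|z|^b-\beta(y)$, where $\beta\geq0$ is smooth, vanishes for $|y|\leq3$, and
equals $1$ for $|y|\geq4$. We have
\[
Q(|z|^b)=b\big((n-1)b-k\big)|z|^{b-2},
\]
and the coefficient is positive. So $Q\psi\geq c|z|^{b-2}$ for $0<|z|\leq2t_0$, if $t_0$
is small. Let $f$ be smooth and convex, with $f=0$ on $(-\infty,\eta]$ and $f'=1$ on
$[2\eta,\infty)$. Take $\phi=\chi(|z|)f(\psi)$, where $\chi$ is a cutoff function equal to
$1$ on $[0,t_0]$ and to $0$ beyond $2t_0$.

The term of $\nabla^2\phi$ containing $f''$ is nonnegative. Hence
$Q\phi\geq cf'(\psi)|z|^{b-2}$ for $|z|\leq t_0$, and $Q\phi\geq-C$ for
$t_0\leq|z|\leq2t_0$, with $C$ independent of $\eta$. Letting $\eta\to0$, we find that
$|z|^{b-2}$ is $\mu$-integrable on $\{|y|\leq3,\ 0<|z|\leq t_0\}$. In particular
\[
\mu\{|y|\leq3,\ 0<|z|\leq t\}\leq Ct^{2-b}\qquad(t\leq t_0).
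\]

Take balls $B^j$ of radius $2\sigma$ about a maximal $\sigma$-separated subset of
$\Sigma\cap\bar B(x,1)$. The sets occurring in $W(B^j)$ have bounded overlap, and they
stay away from $\Sigma$ because $r_*\geq2c_0\sigma$ on them. So
$\limsup_i\sum_jW(B^j)\leq C\sigma^{2-b-\gamma}$, which is less than $1/2$ for small
$\sigma$. The rest of $\bar B(x,1)$ is a compact set without bad points, and $\E$ is
bounded there. \qed

\sect{Integrability of Adjoint Solutions}

We can now show that adjoint solutions are as integrable as they are in $\R^n$.

\begin{theo}\label{int}
Let $1<q<\frac n{n-2}$. If $(M,g)$ satisfies (\ref{H}), every adjoint solution satisfies
$\|m\|_q\leq C\|m\|_1$, where $C=C(n,p,q,D,\kappa,\Lambda)$.
\end{theo}

\Pf It suffices to apply Lemma \ref{blow} to
\[
d\E=m^q\,d\vol,\qquad W(B(y,r))=r^{n-nq}\Big(\int_{B(y,100r)}m\Big)^q .
\]
Indeed, after a definite rescaling, $M$ lies in $\M(\epsilon)$ and is covered by a bounded
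number of unit balls.

Property (i) is clear. For (ii), choose $s>n/2$ whose conjugate exponent $q_0$ exceeds
$q$. The normalization is $\int_{B(x_i,100)}m_i=1$, so Proposition \ref{drift} applies.
By Lemmas \ref{test} and \ref{trans}, for invariant compact sets $E\subset\bar B_3$,
\be\label{small}
\int_{\pi_i^{-1}(E)}m_i\leq C|E|^{1/s}+o(1).
\ee
When $k=n$, the term $o(1)$ is uniform in $E$.

Suppose first that $k<n$. Take balls $B^1,\dots,B^J$ of radius $2\sigma$ about a maximal
$\sigma$-separated subset of $\Sigma\cap\bar B(x,1)$, so that $J\leq C\sigma^{-k}$. Passing
to a subsequence, let $\mu_j=\lim\int_{100B^j}m_i$, arranged in decreasing order. The
balls $100B^j$ have bounded overlap. Applying (\ref{small}) to a union of $l$ Euclidean
balls centered on $\R^k$ gives $l\mu_l\leq C(l\sigma^n)^{1/s}$, that is,
$\mu_l\leq C\sigma^n(l\sigma^n)^{-1/q_0}$. Hence
\[
\lim_i\sum_jW(B^j)\leq C\sum_{l=1}^J\sigma^n(l\sigma^n)^{-q/q_0}\leq C\sigma^{(n-k)(1-q/q_0)},
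\]
which is less than $1/2$ for small $\sigma$. The rest of $\bar B(x,1)$ contains no bad
points, so $\E$ is bounded there.

Now let $k=n$. Here we use a stopping time argument, as in \cite{cp}. The maps $\pi_i$ are
uniformly Lipschitz, so $|\pi_i(U)|\leq C\vol U$. Therefore (\ref{small}) gives
\be\label{eq}
\int_Um_i\leq C(\vol U)^{1/s}+o(1),
\ee
uniformly over measurable $U\subset B(o_i,5/2)$. Fix a large number $L$. The part of
$B(x_i,1)$ where $m_i\leq L$ has $\E$-measure at most $L^{q-1}$.

For $y\in B(x_i,1)$ with $m_i(y)>L$, take the largest $r\leq1$ such that the mean of $m_i$
over $B(y,r)$ is at least $L$. Then $r\leq CL^{-1/n}$. By Vitali's lemma we can select
disjoint balls $B(y_j,r_j)$ of this kind such that the balls $B^j=B(y_j,5r_j)$ cover these
points. By the maximality of $r_j$ we have $W(B^j)\leq CL^qr_j^n$.

Let $V$ be the total volume of the balls $B(y_j,r_j)$. By (\ref{eq}),
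$LV\leq CV^{1/s}+o(1)$, so $V\leq CL^{-q_0}+o(1)$. Thus
$\sum_jW(B^j)\leq CL^{q-q_0}+o(1)$, which is less than $1/2$ when $L$ and then $i$ are
large. \qed

\sect{Proof of Theorems \ref{main} and \ref{large}}

We first solve a differential inequality. For $\eta>0$ let
\[
F_\eta(H)=\tr H-\eta\log\Big(\frac1n\tr e^{-(n-2)H/\eta}\Big).
\]
This function is smooth and concave, $F_\eta(0)=0$, and
$Q\leq F_\eta\leq Q+\eta\log n$. Its derivative has the form $g+(n-2)N$, with $N\geq0$ and
$\tr N=1$.

By the Evans--Krylov theory \cite[Chapter 17]{gt}, the equation
$F_\eta(\nabla^2U)-\beta U=\varphi$ has a smooth solution on $M$ for every $\beta>0$ and
smooth $\varphi$. Letting $\beta\to0$ and using the Krylov--Safonov estimates on the fixed
manifold $M$, one also solves $F_\eta(\nabla^2U)=\varphi-c$ for a suitable constant $c$.
We use no bounds from these existence results.

\begin{prop}\label{abp}
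Assume (\ref{H}), and let $s>n/2$. For every smooth $\varphi\geq0$ there is a smooth $U$
with
\[
0\leq U\leq C\|\varphi\|_s,\qquad QU\geq\varphi-C\|\varphi\|_s ,
\]
where $C=C(n,p,s,D,\kappa,\Lambda)$.
\end{prop}

\Pf Fix $n/2<s_1<s$. We make two preliminary observations.

First, for each smooth $\psi\geq0$ there is $v$ with
\be\label{one}
Qv\geq\psi-C\|\psi\|_{s_1}.
\ee
To see this, solve $F_\eta(\nabla^2v)=\psi-c$, and let $a=F_\eta'(\nabla^2v)$. By
concavity, $\la a,\nabla^2v\ra\leq\psi-c$. The formal adjoint of $\la a,\nabla^2\cdot\ra$
has a smooth positive null function $m$, and $A=ma$ is an adjoint solution. Hence
$c\int m\leq\int\psi m$, and Theorem \ref{int} gives $c\leq C\|\psi\|_{s_1}$. If
$\psi\not\equiv0$, a small $\eta$ now gives (\ref{one}); otherwise take $v=0$.

Second, for every $r<\infty$,
\be\label{two}
Qv\geq-1\ \mbox{ and }\ \max v=0\qquad\mbox{imply}\qquad\|v\|_r\leq C_r .
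\ee
Put $f=1-v\geq1$. Then $\Delta f\leq1$. The mean value inequality for nonnegative
supersolutions \cite[Section 2.2]{tz} bounds the mean of $f$ over a ball of definite size
by $Cf$ at the center. Applied along a chain of balls starting from the minimum point, it
gives $\|f\|_1\leq C$. Moreover
\[
\divg(|\nabla v|^{n-2}\nabla v)\geq|\nabla v|^{n-2}Qv\geq-|\nabla v|^{n-2}.
\]
Multiplying by $f^{2-n}$ and integrating,
\[
(n-2)\int f^{1-n}|\nabla f|^n\leq\int f^{2-n}|\nabla f|^{n-2}\leq\int\big(f^{1-n}|\nabla f|^n\big)^{\frac{n-2}n}.
\]
So $f^{1/n}$ is bounded in $W^{1,n}$, and (\ref{two}) follows from the Sobolev inequality.

We conclude by De Giorgi's iteration with an auxiliary equation, as in \cite{gpt}. By
homogeneity assume $\|\varphi\|_s=1$. Solve $F_1(\nabla^2U)-U=\varphi$. Then $U\leq0$ and
$QU\geq\varphi+U-\log n$. It suffices to bound $U$ from below, and then to add a constant.

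Let $E_t=\{U\leq-t\}$ and $e(t)=\vol E_t/\vol M$, and put $\theta=1/s_1-1/s$. If $e(t)>0$,
choose a smooth $\psi\geq0$ with $\psi\geq\varphi$ on $E_t$ and
$\|\psi\|_{s_1}\leq2e(t)^\theta$. By (\ref{one}) there is $v$ with $\max v=0$ and
$Qv\geq\psi-C_0e(t)^\theta$.

Let $t>C_0$. If the minimum of $U-v$ over $E_t$ occurred at a point with $U<-t$, then at
that point
\[
\varphi+U=F_1(\nabla^2U)\geq F_1(\nabla^2v)\geq\varphi-C_0 ,
\]
which is impossible. So it occurs where $U=-t$, and $v\leq U+t$ on $E_t$. By (\ref{two})
with $r=2/\theta$,
\[
e(t+\tau)\leq\frac{\vol\{v\leq-\tau\}}{\vol M}\leq C\tau^{-r}e(t)^2\qquad(\tau>0).
\]
This forces $e(t)=0$ for some $t\leq C$. \qed

\medskip
\noindent{\em Proof of Theorem \ref{main}.} For small $\epsilon_0$, the volume comparison
of \cite{pw1} gives (\ref{H}), with constants depending only on the data. We may assume
$\bar k(p,\lambda)>0$. Apply Proposition \ref{abp}, with $s=p$, to a smooth
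$\varphi\geq\rho_\lambda$ with $\|\varphi\|_p\leq2\bar k(p,\lambda)$. We get
\be\label{U}
0\leq U\leq\delta,\qquad QU\geq\rho_\lambda-\delta,\qquad\delta=C\bar k(p,\lambda).
\ee
We may assume $(n-2)\delta\leq1/2$. Put $u=\chi(U)$, where
\[
\chi(t)=-\frac1{n-2}\log\big(1-(n-2)t\big).
\]
Then $\chi''=(n-2)\chi'^2$ and $1\leq\chi'(U)\leq2$. So $0\leq u\leq2\delta$, and
\[
Qu-(n-2)|\nabla u|^2\geq\chi'(U)\,QU\geq\rho_\lambda-2\delta .
\]
By (\ref{conf}), $\Ric_{\tilde g}\geq((n-1)\lambda-2\delta)\,g$. Since $g=e^{2u}\tilde g$,
the theorem follows. \qed

\medskip
\noindent{\em Proof of Theorem \ref{large}.} Fix $n/2<s<p$, and let $\lambda=-L/(n-1)$.
Then $\rho_\lambda=(\rho_0-L)_+$, so $\|\rho_\lambda\|_s^s\leq L^{s-p}\|\rho_0\|_p^p$. For
large $L$, Proposition \ref{abp} provides $U$ as in (\ref{U}) with $\delta$ as small as we
like. We finish as before. \qed

\sect{The Collapsed Case}

\noindent{\em Proof of Theorem \ref{coll}{\rm(a)}.} In dimension three the Cordes condition
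holds, and Bochner's formula suffices. It is enough to find $U$ as in (\ref{U}). Let
$K=2|\lambda|$ and $\beta=K+1$. Take a smooth $\varphi\geq\rho_\lambda$ with
$\|\varphi\|_2\leq2\bar k(p,\lambda)$, put $\eta=\|\varphi\|_2$, and solve
$F_\eta(\nabla^2U)-\beta U=\varphi$.

Let $H$ be the traceless part of $\nabla^2U$. Then
\[
\tfrac43\Delta U-\beta U=\varphi-\lambda_{\min}(H)+O(\eta),\qquad\lambda_{\min}(H)^2\leq\tfrac23|H|^2 .
\]
By Bochner's formula,
\[
\|H\|_2^2\leq\tfrac23\|\Delta U\|_2^2+K\|\nabla U\|_2^2+\|\rho_\lambda\|_2\|\nabla U\|_4^2 .
\]
Squaring the equation and integrating, we get
\[
\tfrac{16}9\|\Delta U\|_2^2+\tfrac83\beta\|\nabla U\|_2^2+\beta^2\|U\|_2^2\leq\tfrac43\|H\|_2^2+C\eta^2 .
\]
Hence $Y=\|\Delta U\|_2+\|U\|_2$ satisfies
$Y^2\leq C\|\rho_\lambda\|_2\|\nabla U\|_4^2+C\eta^2$.

For small $\epsilon_0$, Gallot's estimate \cite{g} with exponent $7/4$ bounds the heat
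kernel by $C(t^{-7/4}+1)/\vol M$. So $\|e^{t\Delta}f\|_\infty\leq C(t^{-7/8}+1)\|f\|_2$.
Integrating against $e^{-t}dt$ gives $\|U\|_\infty\leq CY$. Integration by parts now shows
that
\[
\|\nabla U\|_4^2\leq C\|U\|_\infty\|\nabla^2U\|_2\leq CY\big(Y+\|\rho_\lambda\|_2^{1/2}\|\nabla U\|_4\big),
\]
so $\|\nabla U\|_4\leq CY$. For small $\epsilon_0$ we conclude that
$\|U\|_\infty\leq CY\leq C\eta$. Adding a constant to $U$ gives (\ref{U}). \qed

\medskip
\noindent{\em Proof of Theorem \ref{coll}{\rm(b)}.} We start from a Tian--Yau metric
\cite{ty}. This is a complete Ricci-flat metric on a 4-manifold, and its end is asymptotic
to
\[
g_0=z\,(dz^2+dx^2+dy^2)+z^{-1}\theta^2 .
\]
Here $\theta$ is a connection form on a circle bundle over a flat torus, with
$d\theta=dx\wedge dy$. The error and its derivatives are $O(e^{-cz})$
\cite[Section 3]{hsvz}.

Let $R$ be large and $\ell=(\log R)^2$. Interpolate between the Tian--Yau metric and $g_0$
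on $\ell/2\leq z\leq\ell$. For $R\leq z\leq2R$ use
\[
z\,dz^2+R\chi(z/R)\,(dx^2+dy^2)+\big(R\chi(z/R)\big)^{-1}\theta^2,
\]
where $\chi>0$ equals the identity near $1$ and is constant near $2$. Locally this is
$R^3$ times a fixed metric, as one sees by dividing $x,y,z$ by $R$ and $\theta$ by $R^2$.
Doubling along $z=2R$ gives a closed manifold $(X,g_1)$ with $|\Ric|\leq CR^{-3}$,
diameter at most $CR^{3/2}$, and volume comparable to $R^2$.

Put $\nu=(n-2)/2$. By our assumptions on $n$ and $p$, we can choose $\tau$ with
\[
\max\{0,2-\nu\}<\tau<2/p .
\]
Let $t=R^{\tau-3}$ and $f=1-t\chi_1(z/\ell)$, where $\chi_1$ increases from $0$ to $1$ on
$[1,2]$ and is constant on either side. On $M=X\times S^1\times T^{n-5}$ take
\[
g=g_1+f^2d\varphi^2+g_{T^{n-5}} .
\]
The warping changes the Ricci tensor by $O(t)$ on a set of volume $O(\ell^2)$. Since
$R^3t\,(\ell^2/R^2)^{1/p}\to0$, the metrics $R^{-3}g$ have bounded diameter, bounded
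$\|\Ric\|_p$, and $\bar k(p,\lambda)\to0$ for a fixed $\lambda<0$.

Suppose that, for a sequence $R\to\infty$, there are uniformly bounded $u$ such that the
metrics $e^{-2u}R^{-3}g$ have a uniform lower Ricci bound. By (\ref{conf}), for every
$g$-unit vector $e$,
\be\label{lin}
\Delta u+(n-2)\nabla^2u(e,e)\geq-\Ric(e,e)-CR^{-3}.
\ee
We work in one half of the double. Let $\bar u(z)$ be the mean of $u$ over a level set of
$z$.

On the compact region bounded by $z=\ell$, take $e=\partial_\varphi$. It is parallel
there, so integrating (\ref{lin}) gives $\bar u'(\ell)\geq-CR^{-3}\ell^2$.

For $\ell\leq z\leq R$, take $e$ tangent to the fibers of the circle bundle. Then
$\Ric(e,e)=f'/(2z^2f)$. The means of $\Delta u$ and $\nabla^2u(e,e)$ are
$(f\bar u')'/(zf)$ and $-\bar u'/(2z^2)$. So (\ref{lin}) gives
\[
\big(fz^{-\nu}\bar u'\big)'\geq-\tfrac12f'z^{-1-\nu}-CR^{-3}z^{1-\nu}.
\]
Integrating from $\ell$, we get for $2\ell\leq z\leq R$
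\[
fz^{-\nu}\bar u'(z)\geq\tfrac12t\,(2\ell)^{-1-\nu}-CR^{-3}\Big(\ell^{2-\nu}+\int_\ell^Rs^{1-\nu}\,ds\Big).
\]
By the choice of $\tau$, the first term dominates for large $R$. Therefore
\[
\bar u(R)-\bar u(R/2)\geq c\,R^{\tau-2+\nu}\ell^{-1-\nu}\to\infty ,
\]
which contradicts the boundedness of $u$. \qed

\end{document}
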